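# Congruence Testing of Point Sets in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every fixed dimension, a randomized algorithm can decide in $O(n)$ time whether two sets of $n$ points with arbitrary real coordinates are congruent. The machine is a Real-RAM that can round numbers of polynomial size. For sets of polynomially bounded spread, no randomization is needed.

## 1 Problem Statement

**Problem Statement.** Two sets $A,B$ of $n$ points in $\mathbb R^d$ are *congruent* if an isometry maps $A$ onto $B$. For $d\le 3$, this can be decided in $O(n\log n)$ time by classical methods. Kim and Rote [13] reached the same bound for $d=4$, and it has been conjectured for every fixed $d$. Deterministic algebraic algorithms cannot be faster, even on the line [4].

We show that rounding and $O(\log n)$ random bits bring the time down to $O(n)$, in every fixed dimension and for all real inputs. If the *spread* of $A$, the ratio of its largest to its smallest distance, is polynomial in $n$, the algorithm is deterministic. We know of no earlier linear-time algorithm for real inputs, even in the plane. With neither rounding nor random bits, the method takes $O(n\log n)$ time in every fixed dimension. The precise statement is Theorem 6.

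**Problem Set-Up.** Let $n\ge2$, and move both centroids to the origin. If the linear spans of $A$ and $B$ have different dimensions, we reject. If they are proper subspaces, we introduce orthonormal coordinates in each. Thus we may assume that both sets span $\mathbb R^d$. We scale both by the same factor so that the largest norm in $A$ is 1, and we reject unless the same then holds for $B$.

We regard $A$ and $B$ as subsets of $\mathbb C^d$. A unitary matrix $U$ with $UA=B$ sends a real basis to real vectors, so it is real. Hence the congruences are exactly the unitary matrices $U$ with $UA=B$.

## 2 The Computational Model

We start from the Real-RAM of [13]. Arithmetic, comparisons, square roots, trigonometric functions and their inverses, and linear algebra on matrices of constant size (including eigenvalues) are exact and take constant time. We use trigonometric functions only to convert between unit complex numbers and angles.

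We add two operations.

* **Rounding.** For a real number $x$ with $|x|\le n^{O(1)}$, the integer $\lfloor x\rfloor$ is obtained in constant time and may be used in address calculations.
* **Random bits.** These are needed only for inputs of large spread.

Rounding is a real extension of the algebraic model, and so our result does not contradict the lower bound. It is a customary extension in linear-time geometric algorithms [8, 16]. We allow it only for integers of $O(\log n)$ bits. In particular, we cannot use a grid to tell apart points that are extremely close to each other.

Constants hidden in the $O$-notation depend on $d$ and on the constant $c$ of Theorem 6.

## 3 Overview

Section 4 reviews earlier work and names the ideas that we borrow. Sections 5–7 provide the tools: pruning with recorded decisions, a linear-time treatment of very close points, and facts about unitary matrices near the identity.

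Section 8 outlines the algorithm and states the theorem. Sections 9 and 10 reduce the unknown congruence to a diagonal matrix, up to a constant number of choices. Section 11 treats diagonal matrices as translations of a torus, and Section 12 assembles the parts.

## 4 Previous Algorithms

**Up to three dimensions.** Manacher [15] sorts planar points by angle and compares two cyclic strings. Atkinson [4] and Alt, Mehlhorn, Wagener, and Welzl [2] solve the problem in 3-space. All three algorithms take $O(n\log n)$ time.

**Akutsu (1998), Brass and Knauer (2002).** These algorithms [1, 6] match a few points in all relevant ways and recurse in a lower dimension. Following an idea of Matoušek, closest pairs limit the number of choices. Algorithm F below uses closest pairs for the same purpose. With the four-dimensional algorithm as a base case, the deterministic bound is $O(n^{\lceil (d-1)/3\rceil}\log n)$. The Monte Carlo bound is $O(n^{3/2}\log n)$ for $d\le8$ and $O(n^{\lfloor (d-1)/2\rfloor/2}\log n)$ for larger $d$ [13].

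**Kim and Rote (2016).** This is the closest predecessor [13]. The points are pruned until their closest-pair graph is regular enough to yield rotations or reflections. These lead to a constant number of distinguished points or planes, and in the second case to a translation problem on a torus. We take over the pruning principle, the passage from rotations to their invariant subspaces, and the idea of summarizing the cells of a torus by labels. Their arguments with Hopf bundles and Coxeter groups are specific to 4-space. In their place we use a lemma from Frobenius' proof of Jordan's theorem on finite linear groups [10, §36].

**Other settings.** Evdokimov and Ponomarenko [11] and, for rational points, Arvind and Rattan [3] give polynomial algorithms whose exponent does not depend on $d$. Chang, Cheung, Tsai, and Wu [9] give randomized streaming algorithms with fingerprints for rational points in the plane, where only rotations of order 1, 2, or 4 can be symmetries.

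**Techniques.** Closest pairs can be found in linear time with unrestricted rounding and randomization [16], or with restricted rounding if the spread is polynomial [8]. The latter result does not suffice here, because the matrices that we derive from the input can be arbitrarily close together. We handle this with an empty-ring argument of a kind familiar from proximity search, see for example [12]. Comparing sets of real numbers by evaluating a polynomial at a random point is also well known, see for example [7]. Lemma 11 proceeds row by row, as in two-dimensional string matching [5].

## 5 Pruning and Replaying

A *family* is a finite unordered list in which repetitions are allowed. Our procedures make arbitrary choices while they work on data derived from $A$. They record these choices, and the record is then followed on the data derived from $B$.

**Definition.** Let a group $G$ act on the inputs and outputs of a procedure. The procedure is *replayable under $G$* if a run with input $X$ and output $Y$ leaves a record with the following property. For every $R\in G$, the output $RY$ can be computed from the record and $RX$, within the same time bound and without knowing $R$.

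If the input of a replay is not of the form $RX$, the replay may misbehave. We *abandon* it if it exceeds its time bound, attempts an undefined operation, or produces an output that differs from $Y$ in size or type. No congruence is lost in this way. A completed replay proves nothing by itself; the last stage of the algorithm compares all input points.

A *test* assigns to each member $x$ of a family $X$ a value $f_X(x)$ of constant size, such that $f_{RX}(Rx)=f_X(x)$ for all $R\in G$. It may depend on recorded parameters. If a test is not constant on $X$, we pick one of its values $v$. We keep the smaller of the two classes $\{f_X=v\}$ and $\{f_X\ne v\}$, and we record $v$ and the side. This is called *pruning*. It is replayable, and it leaves a nonempty family of at most half the size.

After pruning, the current algorithm restarts with the smaller family. If one pass over $m$ members takes $O(m)$ time, all passes together take $O(m)$ time.

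## 6 Clusters and Closest Pairs

The *$s$-grid* in $\mathbb R^D$ is the tiling by half-open cubes of diameter $s$. Two points in one cell have distance less than $s$. Suppose that we have $m$ points of norm $O(1)$ and that $s\ge (m+1)^{-O(1)}$. Then rounding and radix sort group the points by cells in $O(m)$ time. By sorting shifted copies of the cell indices along with them, we also link each nonempty cell to the $O(1)$ nonempty cells within distance $O(s)$.

In this section, every member $x$ of a family $X$ of size $m$ carries a point $y_x\in\mathbb R^D$ of norm $O(1)$. The dimension $D$ is constant. The group $G$ acts on $\mathbb R^D$ by linear isometries, and $y_{Rx}=Ry_x$.

A nonempty subfamily $C$, whose points have centroid $\bar y$, is a *$\sigma$-cluster* if
$$\|y_x-\bar y\|\le\sigma\ \text{ for } x\in C,\qquad \|y_x-\bar y\|>10\sigma\ \text{ for } x\notin C .$$
For $x\in C$, all points of $C$ are within $2\sigma$ of $y_x$, and all other points are more than $9\sigma$ away. Thus a $\sigma$-cluster is determined by any one of its members, and different $\sigma$-clusters are disjoint.

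**Lemma 1.** *In $O(m)$ time, and replayably, we can either prune $X$ or partition $X$ into $\sigma$-clusters for some $\sigma$ with $m^{-8}/50\le\sigma\le1/50$.*

*Proof.* We first find a scale at which at least one cluster exists. We maintain one of the points $y$, a radius $r$, and the list $L$ of members whose points lie within $r$ of $y$. Initially $y$ is arbitrary and $r=1$.

Suppose that some point $z$ satisfies $r/100<\|z-y\|\le r/2$. The balls of radius $r/200$ around $y$ and $z$ are disjoint and lie in the current ball. We move to the one that contains fewer members and set $r:=r/200$. This takes $O(|L|)$ time and at least halves $|L|$. After at most $\log_2m$ steps and $O(m)$ time, there is no such $z$. At this moment $r\ge200^{-\log_2m}\ge m^{-8}$.

Put $\sigma=r/50$. The points within $r/100$ of $y$ have their centroid within $r/100$ of $y$, so they are within $\sigma$ of this centroid. All other points are more than $r/2-r/100>10\sigma$ away from it. Hence a $\sigma$-cluster exists. We record $\sigma$; the search for it is not replayed.

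Next we find all $\sigma$-clusters, using the $\sigma$-grid. In every nonempty cell we pick a point $y$ and collect the members within $2\sigma$ of $y$. We check whether they form a $\sigma$-cluster by reading the cells within $12\sigma$ of $y$. If the cell meets a cluster, then $y$ belongs to that cluster, and so the cluster is found. Each cell is read $O(1)$ times, and the time is $O(m)$.

Membership in a $\sigma$-cluster is a test, and some member satisfies it. Either all members do, or we prune. ∎

**Lemma 2.** *Suppose that $X$ is partitioned as in Lemma 1, that the points in each cluster coincide, and that the set $Y$ of distinct points has at least two elements. In $O(m)$ time, and replayably, we can either prune $X$ or find the minimum distance $\delta$ in $Y$ together with all pairs at distance $\delta$. Each point is in $O(1)$ such pairs.*

*Proof.* Pick $y\in Y$, and record the distance $\delta>9\sigma$ to its nearest neighbor in $Y$. For each member $x$, we test whether another point of $Y$ is at distance less than $\delta$ from $y_x$.

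To evaluate this test, we place $Y$ in the $\delta$-grid. A point that shares its cell satisfies the test. A point that is alone in its cell reads the cells within distance $\delta$. Each cell is read $O(1)$ times.

The test fails at $y$. If it holds elsewhere, we prune. Otherwise $\delta$ is the minimum distance and every cell contains at most one point of $Y$. The same scan then gives the pairs and the bound on their number. ∎

## 7 Unitary Matrices Close to the Identity

We measure matrices by the Frobenius norm, which makes them points of a Euclidean space. This norm is submultiplicative and unchanged by multiplication with unitary matrices. All projections are orthogonal projections.

**Lemma 3.** *Let $P$ be a projection, and let $Q$ be a Hermitian matrix that commutes with $P$.*

1. *If $Q$ is a projection and $\|P-Q\|<1$, then $P=Q$.*
2. *If $\|P-Q\|<1/2$, then $P$ projects onto the sum of the eigenspaces of $Q$ with eigenvalues greater than $1/2$.*

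*Proof.* Diagonalize $P$ and $Q$ in a common orthonormal basis, and compare the diagonal entries. ∎

The next lemma is classical [10, §36]. We include its proof.

**Lemma 4 (Frobenius).** *In a finite group of unitary matrices, any two elements at distance less than $1/2$ from the identity commute.*

*Proof.* Suppose that $g$ and $h$ form a counterexample. For this $h$, choose $g$ with $\|g-1\|$ minimal. The commutator $u=ghg^{-1}h^{-1}$ satisfies
$$\|u-1\|=\|(g-1)(h-1)-(h-1)(g-1)\|\le2\|g-1\|\,\|h-1\|<\|g-1\| .$$
By minimality, $u$ commutes with $h$. Hence $ghg^{-1}=uh$ commutes with $h$.

Let $P$ be the projection onto an eigenspace of $h$. It is a polynomial in $h$, and $gPg^{-1}$ is a polynomial in $ghg^{-1}$, so these two projections commute. Their distance is $\|(g-1)P-P(g-1)\|\le2\|g-1\|<1$. By Lemma 3, they are equal. Thus $g$ preserves all eigenspaces of $h$ and commutes with $h$, a contradiction. ∎

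The following lemma decides whether a family of matrices is invariant under right multiplication. It does not require the matrices to be well separated.

**Lemma 5.** *Let $X$ be a family of $m$ unitary matrices of constant size, and let $g=x_1^{-1}x_2$ for some members $x_1,x_2$. In $O(m)$ time, we can either prune $X$ or establish that $x\mapsto xg$ permutes the distinct members of $X$. The procedure is replayable under left multiplication by unitary matrices.*

*Proof.* Apply Lemma 1 with $y_x=x$. If it does not prune, let $c(x)$ be the centroid of the cluster of $x$. This matrix is within $1/50$ of a unitary matrix, so it is invertible.

The value $x^{-1}c(x)$ is unchanged when the whole family is multiplied from the left. It is therefore a test, and we prune if it is not constant. If it has the constant value $v$, then $x=c(x)v^{-1}$, and so the members of each cluster coincide.

Now distinct members are more than $9\sigma$ apart. We place $X$ and $Xg$ in the $\sigma$-grid. Each cell contains at most one distinct member of $X$, so one comparison decides whether $xg$ occurs in $X$. With $g$ recorded, this is another test. It holds for $x_1$. If it fails somewhere, we prune. Otherwise $x\mapsto xg$ maps the finite set of distinct members injectively into itself. ∎

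## 8 Overview of the New Algorithm

The algorithm has two phases.

**Splitting.** From a family of vectors in $\mathbb C^k$, $k\ge2$, we extract a constant number of proper subspaces in a replayable way. Algorithm F extends the vectors step by step to orthonormal bases. Each step enlarges the family by at most a constant factor, and it can get stuck only when the desired subspaces have already appeared. Algorithm S then looks at quotients $x^{-1}x'$ of nearby bases. If two of them do not commute, Lemma 4 guarantees that we can prune. Otherwise an eigenspace of one quotient yields the subspaces.

By repeating this, we decompose $\mathbb C^d$ into orthogonal lines for $A$. For $B$, we obtain a constant number of candidate decompositions.

**Translating.** For each candidate, the unknown congruence is a diagonal matrix, that is, a translation of a torus. Algorithm T confines it to a coset of a finite group $H$ with at most $n$ elements. It then replaces the input by a labeling of $H$ with a constant number of bits per element, and it continues with a subgroup of at most half the size. Random bits enter only once, when the original points are summarized.

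**Theorem 6.** *Fix $d\ge1$ and $c\ge1$. On the Real-RAM with rounding, congruence of two $n$-point sets $A,B\subset\mathbb R^d$ can be decided in $O(n)$ space and within the following worst-case times.*

* **(a)** *In $O(n)$ time with $O(\log n)$ random bits. Congruent sets are always accepted. Other sets are accepted with probability at most $n^{-c}$.*
* **(b)** *In $O(n)$ time deterministically, if the spread of $A$ is at most $n^c$.*
* **(c)** *Deterministically in $O(n)$ time plus the time for sorting $O(n)$ real vectors lexicographically. Without rounding, the deterministic time is $O(n\log n)$.*

*The same bounds hold if only orientation-preserving congruences are allowed.*

The proof is completed in Section 12.

## 9 Extending Frames: Algorithm F

A *$j$-frame* in $\mathbb C^k$ is a $k\times j$ matrix $x$ with orthonormal columns. The projection onto its column space is $P_x=xx^*$. A unitary matrix $U$ acts by $x\mapsto Ux$, and on Hermitian matrices by the isometry $Q\mapsto UQU^*$.

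Let $Q$ be a Hermitian matrix that does not commute with $P_x$. Then $Q$ does not map the column space of $x$ into itself, and so $(1-P_x)Qx\ne0$. We normalize the first nonzero column of this matrix and append it to $x$. The result is a $(j+1)$-frame $x[Q]$, and
$$(Ux)[UQU^*]=U\cdot x[Q].\tag{1}$$

**Algorithm F** (*Extend frames*). The input is a nonempty family $X$ of $m$ $j$-frames, where $1\le j<k$. Whenever a step prunes $X$, we return to F1.

* **F1.** [Form clusters.] Apply Lemma 1 with $y_x=P_x$. Let $c(x)$ be the centroid of the cluster of $x$.
* **F2.** [Extend by a centroid.] If there are members $x$ for which $c(x)$ does not commute with $P_x$, return the frames $x[c(x)]$ for all these members.
* **F3.** [Find closest pairs.] (Now the projections in each cluster coincide.) Let $Y$ be the set of distinct projections. If $|Y|\ge2$, apply Lemma 2 to obtain $\delta$ and the closest pairs.
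* **F4.** [Few subspaces?] If $|Y|=1$ or $\delta\ge1$, return the ranges of the projections in $Y$.
* **F5.** [Extend by a neighbor.] Return the frames $x[Q]$ for all $x\in X$ and all $Q\in Y$ with $\|Q-P_x\|=\delta$.

**Lemma 7.** *Algorithm F takes $O(m)$ time and is replayable under $U(k)$. It returns either a nonempty family of $O(m)$ $(j+1)$-frames or a nonempty set of $O(1)$ subspaces of dimension $j$.*

*Proof.* If we reach F3, every $P_x$ commutes with $c(x)$ and lies within $1/50$ of it. By Lemma 3(2), $P_x$ is determined by $c(x)$. This justifies the claim in F3.

In F4, the points of $Y$ lie in a bounded region and have mutual distances at least 1, so $|Y|=O(1)$. In F5, we have $0<\delta<1$. By Lemma 3(1), $Q$ does not commute with $P_x$, and $x[Q]$ is defined. There is at least one closest pair, and each $x$ is extended in $O(1)$ ways.

Each pass takes linear time. Replayability follows from Lemmas 1 and 2 and from (1). ∎

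## 10 From Frames to Subspaces: Algorithm S

**Algorithm S** (*Find subspaces*). The input is a nonempty family $X$ of $m$ matrices in $SU(k)$, where $k\ge2$.

* **S1.** [Form small quotients.] Place $X$ in the $(1/k)$-grid and choose one representative in each nonempty cell. Write $\hat x$ for the representative in the cell of $x$. Let $S$ be the family of quotients $\hat x^{-1}x$.
* **S2.** [Choose a subspace.] If all quotients equal 1, let $g=1$ and let $E$ be any line in $\mathbb C^k$. Otherwise choose $g\ne1$ in $S$, and let $E$ be an eigenspace of $g$.
* **S3.** [Do all quotients commute with $g$?] If so, record $E$ and return the set $\{xE: x\in X\}$.
* **S4.** [Prune.] Choose $h\in S$ with $gh\ne hg$. Apply Lemma 5 to $g$ and, if this does not prune $X$, to $h$. Return to S1.

**Lemma 8.** *Algorithm S takes $O(m)$ time and is replayable under left multiplication by $SU(k)$. It returns a nonempty set of $O(1)$ subspaces different from $0$ and $\mathbb C^k$.*

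*Proof.* Every quotient satisfies $\|\hat x^{-1}x-1\|=\|x-\hat x\|<1/k\le1/2$. A scalar matrix in $SU(k)$ other than 1 has distance at least $2\sin(\pi/k)\ge4/k$ from 1. Hence a quotient $g\ne1$ is not scalar, and $0\ne E\ne\mathbb C^k$ in both cases of S2.

If we return in S3, every quotient maps $E$ onto itself. Thus $xE=\hat xE$ for all $x$. There are only $O(1)$ nonempty cells, so there are $O(1)$ different subspaces. Duplicates are removed in linear time by comparing each subspace with the distinct ones found so far.

Step S4 always prunes. Otherwise the group generated by $g$ and $h$ would act by right multiplication on the distinct members of $X$. This action is free, so the group would be finite, contradicting Lemma 4. It follows that the total time is $O(m)$.

A replay ignores the grid of S1 and the representatives. It repeats the recorded pruning steps of Lemma 5 and forms the subspaces $xE$ with the recorded $E$. On the input $UX$, this gives the subspaces $UxE$. ∎

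**Proposition 9.** *Given $m\ge1$ nonzero vectors in $\mathbb C^k$, where $2\le k\le d$, we can compute in $O(m)$ time a nonempty set of $O(1)$ subspaces different from $0$ and $\mathbb C^k$. The computation is replayable under $U(k)$.*

*Proof.* Normalize the vectors to 1-frames and call Algorithm F up to $k-1$ times. If some call returns subspaces, we are done. Otherwise we obtain $O(m)$ unitary matrices. We replace each of them by its $k$ scalar multiples of determinant 1 and call Algorithm S.

Write a unitary matrix as $U=\lambda U_0$ with $U_0\in SU(k)$. If the vectors are multiplied by $U$, the input of Algorithm S is multiplied by $U_0$. Since $U$ and $U_0$ act in the same way on subspaces, the computation is replayable. ∎

## 11 Translations of a Torus: Algorithm T

Let $\mathbb T^k=\mathbb R^k/\mathbb Z^k$. We identify $t\in\mathbb T^k$ with the diagonal matrix with entries $e^{2\pi it_j}$.

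A *labeled set* is a finite set of pairs, each consisting of a position in $\mathbb T^k$ and a label. A label is a real vector of constant length, and one position may occur with several labels. Given two labeled sets, we want all translations that map the first onto the second and preserve labels.

### 11.1 Finding a Coset

Let $H$ be a finite subgroup of $\mathbb T^k$, and let $\Lambda\supseteq\mathbb Z^k$ be the lattice of all vectors that represent elements of $H$. A *triangular basis* for $H$ is a basis $g_1,\dots,g_k\in[0,1]^k$ of $\Lambda$ in which $g_j$ starts with $j-1$ zeros, followed by the entry $1/m_j$ for a positive integer $m_j$.

Then $|H|=m_1\cdots m_k$, and the box $F=\prod_j[0,1/m_j)$ is a fundamental domain. Every $p\in\mathbb T^k$ has a unique representation
$$p=u+f,\qquad u=\sum_j a_jg_j\in H,\quad 0\le a_j<m_j,\quad f\in F.\tag{2}$$
We find it with $O(1)$ roundings, by determining $a_1,\dots,a_k$ in this order.

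**Lemma 10.** *In $O(m)$ time, and replayably under translations, a nonempty family of $m$ points of $\mathbb T^k$ can be reduced to a subfamily whose distinct members form a coset $x_0+H$ of a finite group. We also obtain a triangular basis for $H$.*

*Proof.* Pick a member $x_0$, and let $Z\subset\mathbb R^k$ consist of all vectors that represent the differences $x-x_0$. For each $j$, choose $g_j\in Z\cap[0,1]^k$ that starts with $j-1$ zeros and has the smallest positive $j$-th entry $\gamma_j$. The unit vector $e_j$ is always a candidate, and a linear scan finds $g_j$. Apply Lemma 5 to $g_1,\dots,g_k$, and restart whenever it prunes.

If it does not prune, $Z$ is invariant under the lattice $\Lambda$ generated by the $g_j$. Every element of $Z$ can be moved by $\Lambda$ into the box $\prod_j[0,\gamma_j)$. The only element of $Z$ in this box is 0, since the first nonzero entry of any other would contradict the choice of some $g_j$. Hence $Z=\Lambda$. Finally, $e_j\in\Lambda$ implies that $1/\gamma_j$ is an integer. ∎

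### 11.2 Replacing Words by Bits

A *word* is a finite sequence of real numbers. Let $\alpha$ and $\beta$ assign a word to each element of $H$. We say that $h\in H$ *carries $\alpha$ to $\beta$* if $\beta(u+h)=\alpha(u)$ for all $u\in H$.

We cannot afford to sort the words in order to name them. The next lemma gets by with cyclic string algorithms. It uses the fact that the lexicographically least rotation of a cyclic string, and all positions at which it starts, can be found in linear time by comparing symbols [18, 14].

**Lemma 11.** *Let $H$ be given by a triangular basis, and let the words of $\alpha$ and $\beta$ have total length $N$. In $O(N+|H|)$ time, we can either establish that no element carries $\alpha$ to $\beta$, or compute $\alpha',\beta'\colon H\to\{0,1\}^k$ such that the same elements carry $\alpha'$ to $\beta'$ as carry $\alpha$ to $\beta$.*

*Proof.* Let $H_j$ be generated by $g_j,\dots,g_k$, so that $H_1=H$ and $H_{k+1}=0$. A coset $C$ of $H_j$ consists of $m_j$ cosets $C_a=C_0+ag_j$ of $H_{j+1}$, where $a$ is taken modulo $m_j$. Introduce symbols $\#_1<\dots<\#_k$ that are smaller than all real numbers.

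We define a string $w_\alpha(C)$ for every coset of every $H_j$, starting with $w_\alpha(\{u\})=\alpha(u)$. For $j=k,\dots,1$ and a coset $C$ of $H_j$, let $w_\alpha(C)$ be the least rotation of the cyclic string
$$\#_j\,w_\alpha(C_0)\;\#_j\,w_\alpha(C_1)\;\cdots\;\#_j\,w_\alpha(C_{m_j-1}).$$
This rotation begins with $\#_j$, which is the smallest symbol present. We *mark* $C_a$ if the least rotation starts at the separator in front of $w_\alpha(C_a)$. The $j$-th bit of $\alpha'(u)$ tells whether $u+H_{j+1}$ was marked at level $j$. Each of the $k$ levels takes $O(N+|H|)$ time.

We do the same for $\beta$. If $h$ carries $\alpha$ to $\beta$, then $w_\beta(C+h)=w_\alpha(C)$ for all cosets, and $h$ preserves the marks. Thus $h$ carries $\alpha'$ to $\beta'$, and $w_\alpha(H)=w_\beta(H)$. If these two strings differ, we report that there is no such $h$.

Assume now that they are equal and that $h$ carries $\alpha'$ to $\beta'$. We show by induction on $j=1,\dots,k+1$ that $w_\beta(C+h)=w_\alpha(C)$ for every coset $C$ of $H_j$. For $j=1$, this is the assumption.

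For the step, choose a part $C_a$ of $C$ that is marked for $\alpha$. Then $C_a+h$ is marked for $\beta$. The two cyclic strings, read from these parts, are $w_\alpha(C)$ and $w_\beta(C+h)$, and these are equal. Cutting them at the symbols $\#_j$ gives $w_\beta(C_{a+b}+h)=w_\alpha(C_{a+b})$ for all $b$. This completes the step. The case $j=k+1$ says that $h$ carries $\alpha$ to $\beta$. ∎

### 11.3 The Iteration

**Algorithm T** (*Find all translations*). The input consists of two labeled sets $\tilde A,\tilde B$ with $m\ge1$ elements each.

* **T1.** [Initialize.] Let $X$ and $X'$ be the families of positions in $\tilde A$ and $\tilde B$. Set $\tau:=0$.
* **T2.** [Find a coset.] Apply Lemma 10 to $X$, obtaining $x_0+H$. Replay it on $X'$. If the replay is abandoned, return $\emptyset$. Otherwise pick a surviving member $x_0'$. Translate $\tilde A$ by $-x_0$ and $\tilde B$ by $-x_0'$, and add $x_0'-x_0$ to $\tau$.
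* **T3.** [Collect cell contents.] Write every position as $u+f$ according to (2). The *content* of $u\in H$ in $\tilde A$ is the set of pairs $(f,\ell)$ for which $\tilde A$ has the position $u+f$ with label $\ell$. Encode it as a word $\alpha(u)$. Define $\beta(u)$ in the same way for $\tilde B$.
* **T4.** [Replace words by bits.] Apply Lemma 11. If it finds that there is no solution, return $\emptyset$. Otherwise replace $\tilde A$ and $\tilde B$ by the set $H$, labeled by $\alpha'$ and by $\beta'$, respectively.
* **T5.** [Constant labels?] If $\alpha'$ is constant, return $\tau+H$ if $\beta'$ is the same constant, and $\emptyset$ if not.
* **T6.** [Prune by label.] Prune $H$ by the value of $\alpha'$ to obtain $X$. Apply the same decision to $\beta'$ to obtain $X'$. Return to T2.

The encoding in T3 must give equal words to equal contents, and the total length must be linear in the size of the current sets. We call it *faithful* if different contents get different words. The encoding for the first round is chosen in Section 12.

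In every later round, all positions lie in the group $H^-$ of the previous round, and so do the new group $H$ and the offsets $f$. Their coordinates are multiples of $1/|H^-|$. We radix sort the elements by $(u,f)$ and list the pairs $(f,\ell)$ of each content in this order. This encoding is faithful and takes $O(|H^-|)$ time.

**Lemma 12.** *Apart from the encoding in the first round, Algorithm T takes $O(m)$ time. It returns $\emptyset$ or a coset $\tau+H$ with $|H|\le m$, together with a triangular basis. The output contains every translation from $\tilde A$ to $\tilde B$. If the first encoding is faithful, it contains nothing else.*

*Proof.* On entry to T2, every translation $t$ between the current labeled sets maps $X$ to $X'$. If there is such a $t$, the replay succeeds and leaves the coset $x_0+H+t$. Therefore $t\in x_0'-x_0+H$. After the sets have been shifted, all translations between them lie in $H$.

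An element $h\in H$ is such a translation if and only if it matches the content of $u$ in $\tilde A$ with the content of $u+h$ in $\tilde B$, for all $u$. In that case $h$ carries $\alpha$ to $\beta$, and the converse holds for a faithful encoding. By Lemma 11, these $h$ are exactly the translations between the new labeled sets of T4. The variable $\tau$ accounts for the shifts, and T5 is clearly correct.

The first round takes $O(m)$ time and produces a group with at most $m$ elements. Every later round takes $O(|H^-|)$ time, and $|H|\le|X|\le|H^-|/2$ because of T6. The times form a geometric series. ∎

## 12 Proof of Theorem 6

**Reduction to diagonal matrices.** We maintain an orthogonal decomposition $\mathbb C^d=V_1\oplus\dots\oplus V_s$ and a list of $O(1)$ orthogonal decompositions $(W_1,\dots,W_s)$ with $\dim W_i=\dim V_i$. The invariant is that every congruence maps $(V_1,\dots,V_s)$ to an entry of the list. Initially $s=1$.

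Suppose that $k=\dim V_i\ge2$. We project $A$ onto $V_i$ and omit zero vectors. The resulting family is nonempty, because $A$ spans $\mathbb C^d$. We apply Proposition 9 in an orthonormal basis of $V_i$, pick one of the resulting subspaces $E$, and split $V_i$ into $E$ and its orthogonal complement in $V_i$.

For each entry of the list, we replay this computation on the nonzero projections of $B$ onto $W_i$, in any orthonormal basis. We replace the entry by one refinement for each resulting subspace of dimension $\dim E$. If the replay is abandoned, we delete the entry.

A congruence $U$ that belongs to an entry maps the projections of $A$ to those of $B$. In the chosen bases, it acts as an element of $U(k)$. Hence $UE$ is among the replayed subspaces, and the invariant is preserved.

After $d-1$ such steps and $O(n)$ time, all $V_i$ are lines. Fix an entry of the list, and choose a unit vector on each $V_i$ and each $W_i$. Write $A$ in the first basis and $B$ in the second. The congruences that belong to this entry are exactly the elements $t\in\mathbb T^d$ that map $A$ onto $B$.

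**Separating the supports.** For $I\subseteq\{1,\dots,d\}$, let $A_I$ and $B_I$ consist of the points whose nonzero coordinates are exactly those in $I$. Diagonal matrices preserve these classes, so we discard the entry unless $|A_I|=|B_I|$ for all $I$.

Let $I\ne\emptyset$ and $A_I\ne\emptyset$, and put $k=|I|$. We represent a point of $A_I$ or $B_I$ by the position $(\arg z_j/2\pi)_{j\in I}\in\mathbb T^k$ with the label $(|z_j|)_{j\in I}$. Algorithm T then determines the admissible values of $t_I=(t_j)_{j\in I}$. Altogether it is called $O(1)$ times.

**Encoding the contents.** In the first round of each call, a content is a set $K$ of at most $n$ vectors $p=(f,\ell)\in\mathbb R^{2k}$. The three parts of the theorem differ only in how these sets are encoded.

(a) We choose $r_0,\dots,r_{2d}$ independently and uniformly from $\{1,\dots,M\}$, and we encode $K$ by the single number
$$\prod_{p\in K}\bigl(r_0-r_1p_1-\dots-r_{2k}p_{2k}\bigr).$$
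This takes $O(n)$ time in total. By unique factorization, different sets give different polynomials in $r_0,\dots,r_{2k}$, of degree at most $n$. A nonzero polynomial of degree at most $n$ vanishes at such a random point with probability at most $n/M$ [17].

The first-round contents do not depend on the random numbers, and there are $O(n)$ of them over all calls. Hence all encodings are faithful except with probability $O(n^3/M)$. This is at most $n^{-c}$ for a suitable power of two $M=O(n^{c+3})$.

(b) The diameter of $A$ is at least 1, so its minimum distance is at least $n^{-c}$. We turn each pair $(f,\ell)$ back into the point $(\ell_je^{2\pi if_j})_j\in\mathbb C^k$. The points of one content are then the images of input points under a common diagonal unitary matrix.

We radix sort all these points by $u$ and by their cell in the $n^{-c}$-grid, in $O(n)$ time. A content of $A$ has at most one point in each cell. If a content of $B$ has two, the sets are not congruent. Otherwise we list the points of each content in the order of their cells. This word depends only on the content and determines it, so the encoding is faithful.

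(c) We list the vectors of each content in lexicographic order. One sort produces all these lists, and the encoding is faithful.

**Intersecting the cosets.** If some call of Algorithm T returns $\emptyset$, we discard the entry. Otherwise each call gives a condition $t_I\in\tau+H$. Let $\Gamma$ be the matrix whose columns are the triangular basis for $H$. Since $\Gamma\mathbb Z^k\supseteq\mathbb Z^k$, the inverse $\Gamma^{-1}$ is an integer matrix. Its entries are $O(n)$ by Cramer's rule, because $\det\Gamma=1/|H|$. The condition is equivalent to
$$\Gamma^{-1}t_I\equiv\Gamma^{-1}\tau\pmod 1 .$$

Together, these conditions form a system $Nt\equiv b\pmod1$ with $O(1)$ rows. The integer matrix $N$ has rank $d$, because every index occurs in the support of some point of $A$.

We eliminate column by column, applying the extended Euclidean algorithm to two rows at a time. There are $O(1)$ such unimodular steps, so all entries remain $n^{O(1)}$ and the time is $O(\log n)$. The result is a nonsingular triangular system $N't\equiv b'$, followed by rows whose left-hand side is zero. It is solvable if and only if the right-hand sides of these last rows are integers. In that case the solutions are $N'^{-1}(b'+\mathbb Z^d)$.

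**Conclusion.** We accept if the system is solvable for some entry of the list. By Lemma 12, every congruence solves one of the systems, whatever the random numbers are. If all encodings are faithful, every solution is a congruence. Apart from the sorting in (c), the time and space are $O(n)$. Each rounding can be replaced by a binary search of $O(\log n)$ steps, which gives the last claim of (c).

It remains to consider orientation. If the original sets lie in hyperplanes, a reflection in a hyperplane containing $B$ corrects the orientation of any congruence. Otherwise the condition $\det U=1$ prescribes $t_1+\dots+t_d$ modulo 1, and we add it as one more row of the system. ∎

## 13 Concluding Remarks

The algorithm computes more than a yes-or-no answer. For sets that span the space, it describes all congruences as a union of $O(1)$ cosets of abelian groups. In case (a), this description is correct with probability at least $1-n^{-c}$. Taking $B=A$ gives the symmetry group of a point set in linear time.

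**Rounding and randomness.** Linear time is needed to read the input, so the bounds in Theorem 6(a) and (b) are optimal. For arbitrary real inputs, however, we need both additions to the algebraic model. The lower bound shows that they cannot both be dropped, but we have not been able to drop either one. In particular, we leave open whether a randomized algorithm without rounding can run in linear time. For deterministic algorithms with rounding, the only superlinear step that remains is the encoding of the first-round contents.

**Practical implementability.** The bounds count exact operations on real numbers, not bit operations. The constants come from grids and packings in spaces of matrices, and they grow rapidly with $d$. We have not tried to optimize them, and we make no claim about inputs with measurement errors.
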